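\documentclass[10pt]{amsart}

\usepackage{amsmath, amsfonts, amssymb, amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{conjecture*}{Conjecture}

\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Gd}{\widehat{G}}
\newcommand{\Acusp}{\mathcal{A}_0}
\newcommand{\Afull}{\mathcal{A}_{\rm full}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Sato-Tate and Whittaker coefficients over function fields]{The Sato-Tate law and Whittaker coefficients \\ over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

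\begin{abstract}
Let $\bf G$ be a split semisimple group over a global function field of any characteristic. We prove that almost all cusp forms on $\bf G$, with a power saving in the level, have a Zariski dense Langlands parameter, and hence obey the Sato-Tate law. For simple adjoint groups, we then prove that the Lapid-Mao formula for Whittaker coefficients holds on average, with arbitrary generic supercuspidal components prescribed at finitely many places.
\end{abstract}

\maketitle

\section*{Introduction}

The Ramanujan Conjecture says where the Satake parameters of a generic cusp form lie. The Sato-Tate law says how they are distributed. We study the second question, together with the size of Whittaker coefficients, for the following data:
\begin{enumerate}
   \item a global function field $k$ with ad\`ele ring $\A$ and constant field $\mathbb{F}_q$, with no condition on $q$;
   \item a split semisimple group $\bf G$ over $k$, with dual group $\Gd$;
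   \item a cuspidal automorphic representation $\pi$ of ${\bf G}(\A)$, generic or not, with a non-zero vector fixed by the principal congruence subgroup of level $N$.
\end{enumerate}
V. Lafforgue \cite{LaV} attaches to $\pi$ a Galois parameter with values in $\Gd$. We call $\pi$ \emph{full} if this parameter has Zariski dense image. For a full $\pi$, the theorems of Deligne and L. Lafforgue give all that one expects of the unramified components. They are tempered, and their Satake parameters are equidistributed for the Sato-Tate measure of $\Gd$. For every non-trivial irreducible representation $r$ of $\Gd$, the partial $L$-function $L^S(s,\pi,r)$ is a polynomial in $q^{-s}$ whose zeros in $\Re(s) > 0$ lie on the critical line.

Lomel\'i \cite{Lo} developed the Langlands-Shahidi method over function fields, and reduced the Riemann Hypothesis for its $L$-functions to the Ramanujan Conjecture. The latter has since been studied in \cite{SaTe,CiHa}. It is proved at level one, in Arthur's form, in \cite{GLR}. At arbitrary level, it is proved for split simple adjoint groups at the unramified places in \cite{OA1}, and for the exceptional ones at all places in \cite{OA2}. These results do not determine the image of the parameter, since a tempered form can be a lift from a smaller group. Examples with large image come from rigid automorphic data \cite{HNY}, and globalizations with irreducible parameter are constructed in \cite{GHS}.

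Our first result, Theorem~\ref{mainthm}, is that almost every cusp form is full. Write $\Acusp(N)$ for the cusp forms of level $N$, and $\Afull(N)$ for the part coming from full representations. Then
\begin{equation*}
   \dim \Afull(N) = \dim \Acusp(N) \left( 1 + O(q^{-\delta \deg N}) \right),
\end{equation*}
where $\delta > 0$ depends only on the root datum of $\bf G$. The divisor $N$ may have arbitrary multiplicities. Thus CAP forms, endoscopic forms and all other lifts from smaller groups are bounded at once.

The second result concerns Whittaker coefficients. The Langlands-Shahidi method rests on a formula for the Whittaker coefficient of an Eisenstein series as the inverse of an $L$-value. For a cusp form $\varphi$, there is a formula of the shape
\begin{equation*}
   |{\rm Wh}(\varphi)|^2 = \frac{\rho(\pi)}{\vol({\bf G}(k) \backslash {\bf G}(\A))} \, \frac{\Delta^S}{L^S(1,\pi,{\rm Ad})} \int_{{\bf U}(k_S)} \langle \pi(u)\varphi,\varphi \rangle \overline{\psi}(u) \, du,
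\end{equation*}
with an unknown constant $\rho(\pi)$ and an explicit product of zeta values $\Delta^S$. The conjecture of Lapid and Mao \cite{LaMa}, which sharpens one of Sakellaridis and Venkatesh \cite{SaVe}, predicts $\rho(\pi) = 1$ when $\pi$ is full and globally generic. Over number fields it has been treated group by group: see \cite{LaMa} for ${\rm GL}_n$, and \cite{Wh1,Wh2} for recent work on classical groups and $G_2$. In Theorem~\ref{LMthm} we prove, for every split simple adjoint group over $k$, that $\rho(\pi)$ has mean value one, with a power saving. The families have prescribed generic supercuspidal components of any depth, and the statement survives further conditions on finitely many Satake parameters.

We do not prove the Lapid-Mao conjecture for an individual $\pi$, and we do not prove multiplicity one. Remark~\ref{finalremark} explains what the average implies about these questions.

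Section~\ref{local} is local. Its main point is Proposition~\ref{slopes}, a linear bound for the wild ramification of a Genestier-Lafforgue parameter in terms of the level. It is obtained by playing the automorphisms of the local field against the dependence of $\varepsilon$-factors on the additive character.

In Section~\ref{hecke} we use the Riemann Hypothesis to construct a short Hecke operator that is large on the whole orthogonal complement of $\Afull(N)$, continuous spectrum included. Bounding exceptional forms by the bias of their Hecke eigenvalues is an idea from analytic number theory, see Duke-Kowalski \cite{DuKo} and Michel-Venkatesh \cite{MiVe}. Removing Eisenstein series by Hecke operators goes back to Lindenstrauss-Venkatesh \cite{LiVe}.

Section~\ref{lg} supplies the vectors to which this operator is applied. They are Poincar\'e series, of the kind used for globalization in \cite{Lo,GaLo}. The two theorems are proved in Section~\ref{main}. There we remove the weight $L(1,\pi,{\rm Ad})^{-1}$ as Kowalski and Michel do for ${\rm GL}_2$ \cite{KoMi}. We use neither the stable trace formula nor the results of \cite{SaTe,CiHa,GLR,OA1,OA2}.

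\section{Local parameters and local measures}\label{local}

In this section $F = \mathbb{F}(\!(\varpi)\!)$, where $\mathbb{F}$ is a finite field of characteristic $p$ and cardinality $q_F$. We write $\mathcal{O}$ for its ring of integers and $\mathfrak{p}$ for the maximal ideal. Throughout the article, split groups are regarded as defined over $\mathbb{F}_p$. We fix a prime $\ell \neq p$ and identify $\overline{\mathbb{Q}}_\ell$ with $\mathbb{C}$.

\subsection{Local notation}
The \emph{slopes} of a representation of the Weil group $\mathcal{W}_F$ are the ratios of Swan conductor to dimension of its irreducible constituents. A character of $F^\times$ that is trivial on $1+\mathfrak{p}^M$, $M \geq 1$, has slope at most $M-1$.

Let $\bf M$ be a split connected reductive group. Genestier and Lafforgue attach to each irreducible smooth representation $\pi$ of ${\bf M}(F)$ a semisimple parameter $\sigma_\pi : \mathcal{W}_F \rightarrow \widehat{M}$. If $\pi$ is a local component of a cuspidal representation, then $\sigma_\pi$ is the semisimplification of the restriction of the global parameter \cite[Th\'eor\`eme~0.1]{GeLa}. The map $\pi \mapsto \sigma_\pi$ is intrinsic to $F$, so it commutes with automorphisms of $F$. This can also be seen from its agreement \cite{LiHu} with the purely local construction of \cite{FaSc}.

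\subsection{A bound for the slopes}
For $n \geq 1$, let $\mathcal{N}_n$ be the group of continuous $\mathbb{F}$-automorphisms $\theta$ of $F$ with $\theta(\varpi)/\varpi \in 1+\mathfrak{p}^n$. Put
\[ \partial = \varpi \frac{d}{d\varpi}, \qquad a_\theta = \frac{\partial \theta(\varpi)}{\theta(\varpi)}, \]
so that $\theta$ multiplies the differential $d\varpi/\varpi$ by $a_\theta$.

\begin{lemma}\label{tensor}
Let $m, M \geq 1$ and $\gamma \in F^\times$. If $\theta(\gamma) \gamma^{-1} a_\theta^{-m} \in 1+\mathfrak{p}^M$ for all $\theta \in \mathcal{N}_n$, then $M \leq 5m^3n$.
\end{lemma}
\begin{proof}
We use induction on $m$, and may assume $M \geq 2n+4$. Let $b = \partial\gamma/\gamma \in \mathcal{O}$. For $j \geq n$, the automorphism $\theta(\varpi) = \varpi(1+\varpi^j)$ satisfies
\[ a_\theta \equiv 1 + j\varpi^j, \qquad \theta(\gamma)/\gamma \equiv 1 + b\varpi^j \pmod{\mathfrak{p}^{2j}}. \]
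So if $M/2 \leq j < M$, the hypothesis gives $b \equiv mj \bmod \mathfrak{p}^{M-j}$. We apply this to $j = \lceil M/2 \rceil$ and to $j+1$. It follows that $p$ divides $m$ and that $b \in \mathfrak{p}^{M'}$, where $M' = \lfloor M/2 \rfloor$.

Write $\gamma = \varpi^i u$ with $u$ a unit. Since $b = i + \partial u/u$, we see that $p$ divides $i$ and $\partial u \in \mathfrak{p}^{M'}$. As $\mathbb{F}$ is perfect, $\gamma \in \gamma_1^p(1+\mathfrak{p}^{M'})$ for some $\gamma_1$. Taking $p$-th roots, we find that $\gamma_1$ satisfies the hypothesis with $m/p$ and $M_1 = \lceil M'/p \rceil$. By induction, $M \leq 3pM_1 \leq p^3 M_1 \leq 5m^3n$.
\end{proof}

Let $K_n$ be the kernel of ${\bf M}(\mathcal{O}) \rightarrow {\bf M}(\mathcal{O}/\mathfrak{p}^n)$. The constant in the next proposition is far from optimal; only the linearity in $n$ matters to us.

\begin{proposition}\label{slopes}
Let $\pi$ be an irreducible smooth representation of ${\bf M}(F)$ with $\pi^{K_n} \neq 0$, $n \geq 1$. For every representation $r$ of $\widehat{M}$, the slopes of $r \circ \sigma_\pi$ are at most $10 (\dim r)^3 n$.
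\end{proposition}
\begin{proof}
We begin with an observation familiar from the theory of close local fields \cite{Ka}. Let $\theta \in \mathcal{N}_n$. It acts trivially on ${\bf M}(\mathcal{O})/K_n$, and $\theta(\lambda(\varpi)) \in \lambda(\varpi)K_n$ for each cocharacter $\lambda$ of a split maximal torus. By the Cartan decomposition, $\theta$ fixes every double coset of $K_n$. It thus acts trivially on the Hecke algebra of $K_n$, and $\pi \circ \theta \cong \pi$. Hence the class of $r \circ \sigma_\pi$ is fixed by $\theta$.

Suppose its largest slope $s$ is positive. Let $\Sigma$ be the sum of the constituents of slope $s$, and put $m = \dim \Sigma$ and $M = \lceil s/2 \rceil$. The class of $\Sigma$ is also fixed by $\theta$. Take $\psi(x) = \psi_0({\rm res}(x \, d\varpi/\varpi))$, with $\psi_0$ a non-trivial character of $\mathbb{F}$, and set
\[ e(\chi,\psi) = \varepsilon(\Sigma \otimes \chi,\psi)/\varepsilon(\Sigma,\psi). \]
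By Deligne and Henniart \cite[Th\'eor\`eme~4.6]{DeHe}, there is a $\gamma \in F^\times$ such that $e(\chi,\psi) = \chi(\gamma)$ for all characters $\chi$ of slope less than $s/2$. These include the characters trivial on $1+\mathfrak{p}^M$.

Invariance of the residue gives $\psi(\theta^{-1}x) = \psi(a_\theta x)$. By transport of structure and the dependence of $\varepsilon$-factors on the additive character, every $\chi$ trivial on $1+\mathfrak{p}^M$ satisfies
\[ \chi(\theta\gamma) = e(\chi \circ \theta,\psi) = e(\chi,\psi \circ \theta^{-1}) = \chi(a_\theta)^m \chi(\gamma). \]
Lemma~\ref{tensor} now gives $s \leq 2M \leq 10m^3n$.
\end{proof}

\subsection{Two measures}\label{measures}
Let $\bf G$ be split semisimple, with Borel subgroup ${\bf T}{\bf U}$. Let $d_1, d_2, \ldots$ be the degrees of its Weyl group; each is at least $2$. We give ${\bf G}(\mathcal{O})$ and ${\bf U}(\mathcal{O})$ volume one. The Satake transform of a spherical Hecke function $h$ is denoted by $\hat{h}$. For a representation $r$ of $\Gd$, let $h_r$ be the function with $\hat{h}_r = \tr r$. It is supported on the double cosets of the $\lambda(\varpi)$ with $\lambda$ a weight of $r$, and its adjoint is $h_{r^\vee}$.

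The Sato-Tate measure $\mu^{\rm ST}$ is the image of Haar probability measure on the conjugacy classes of a maximal compact subgroup of $\Gd$. By the theorems of Molien and Chevalley,
\begin{equation}\label{molien}
   \int \det(1 - u\,{\rm Ad}(s))^{-1} \, d\mu^{\rm ST}(s) = \prod_i (1-u^{d_i})^{-1}, \qquad |u| < 1.
\end{equation}
The Plancherel measure $\mu^{\rm Pl}_F$ is a probability measure on the same space. Macdonald's formula \cite{Mac} reads
\begin{equation}\label{macdonald}
   h(1) = \int \hat{h} \, d\mu_F^{\rm Pl}, \qquad d\mu_F^{\rm Pl}(s) = \frac{\prod_i (1-q_F^{-d_i})}{\det(1-q_F^{-1}{\rm Ad}(s))} \, d\mu^{\rm ST}(s).
\end{equation}

Call a character $\psi$ of ${\bf U}(F)$ \emph{unramified} if, on each simple root group, it is trivial on $\mathcal{O}$ and not on $\mathfrak{p}^{-1}$, and it is trivial on the other root groups. For such a character,
\begin{equation}\label{CS}
   \int_{{\bf U}(F)} h(u)\psi(u) \, du = \int \hat{h} \, d\mu^{\rm ST}.
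\end{equation}
Indeed, let $W_s$ be the spherical Whittaker function with Satake parameter $s$ and $W_s(1) = 1$. By the Casselman-Shalika formula \cite{CaSh} and orthogonality of characters, $\int W_s \, d\mu^{\rm ST}(s)$ is supported on ${\bf U}(F){\bf G}(\mathcal{O})$, where it is given by $\psi$. Integrating it against $h$ gives \eqref{CS}.

\section{Hecke operators and monodromy}\label{hecke}

\subsection{Global notation}
From now on $k$ is the function field of a smooth projective geometrically connected curve $X$ over $\mathbb{F}_q$, and $\bf G$ is split semisimple. For a place $x$ we write $q_x = q^{\deg x}$. Implied constants may depend on $k$, $\bf G$ and any data declared fixed. The letter $\delta$ denotes a positive number depending only on the root datum, which may decrease from line to line.

Let $K = \prod_x {\bf G}(\mathcal{O}_x)$, of volume one, and put $\mathsf{v} = \vol({\bf G}(k) \backslash {\bf G}(\A))$. Let $N \neq 0$ be an effective divisor with support $S$, and let $K(N) \subset K$ be the principal congruence subgroup. We set
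\[ L^2(N) = L^2({\bf G}(k) \backslash {\bf G}(\A)/K(N)). \]
Its subspace $\Acusp(N)$ of cusp forms is finite dimensional \cite{Ha}. The spherical Hecke algebra $\mathcal{H}^S$ of the places outside $S$ acts on $L^2(N)$ by bounded operators ${\rm R}(h)$. We write $h_{r,x}$ for the function $h_r$ at the place $x$.

Fix a closed embedding ${\bf G} \subset {\rm SL}_m$ over $\mathbb{F}_p$, given by the sum of a representation and its dual. The \emph{height} of $g \in {\bf G}(\A)$ is
\[ \hgt(g) = \sum_x \deg x \cdot \max_{i,j} \left( -\ord_x g_{ij} \right). \]
Each term is non-negative. The height is bi-invariant under $K$, subadditive, and invariant under inversion. The height of a compactly supported function is the largest height on its support. There is a constant $c_r \geq 1$, depending only on the root datum and $r$, such that
\begin{equation}\label{heckeheight}
   \hgt(h_{{\rm Sym}^j r,x}) \leq c_r \, j \deg x, \qquad j \geq 1.
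\end{equation}

\subsection{Full representations}
Let $Y = X - S$. By a \emph{parameter of level $N$} we mean a continuous semisimple homomorphism $\sigma$ from the Weil group of $Y$ to $\Gd(\overline{\mathbb{Q}}_\ell)$, such that for all $r$ and all $x \in S$ the slopes of $r \circ \sigma$ at $x$ are at most $10(\dim r)^3 \ord_x N$. Its geometric monodromy group $H_\sigma$ is the Zariski closure of the image of the geometric fundamental group. It is a reductive group, possibly disconnected.

We call $\sigma$ \emph{full} if $H_\sigma = \Gd$. This is the same as having Zariski dense image, because $\Gd$ has no non-trivial commutative quotient.

\begin{lemma}\label{testrep}
There is a representation $V$ of $\Gd$ with the following property. Let $E$ be the $\Gd$-stable complement of the invariants in ${\rm End}(V)$. Then $E^H \neq 0$ for every proper reductive subgroup $H$ of $\Gd$.
\end{lemma}
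\begin{proof}
Let the $\Gd_i$ be the simple adjoint quotients of $\Gd$. By Jordan's theorem, the irreducible representations of the finite subgroups of $\Gd_i$ have bounded dimension. Choose an irreducible representation $V_i$ of $\Gd_i$ of larger dimension, and let $V = {\rm Lie}(\Gd) \oplus \bigoplus_i V_i$.

If $E^H = 0$, then every $H$-equivariant projector on $V$ is $\Gd$-equivariant. So every $H$-stable subspace is $\Gd$-stable, and ${\rm Lie}(H)$ is an ideal. If this ideal were proper, $H$ would have finite image in some $\Gd_i$ and would act reducibly on $V_i$. Hence $H = \Gd$.
\end{proof}

We fix $V$ and $E$. Note that $E$ is self-dual and has no $\Gd$-invariants.

Let $\pi$ be a cuspidal representation with $\pi^{K(N)} \neq 0$, and let $s_x(\pi)$, $x \notin S$, be its Satake parameters. By \cite[Th\'eor\`eme~0.1]{LaV} and Proposition~\ref{slopes}, there is a parameter $\sigma$ of level $N$ such that $s_x(\pi)$ is the class of the semisimple part of $\sigma({\rm Fr}_x)$.

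\begin{definition}
We say that $\pi$ is \emph{full} if $\sigma$ is. We let $\Afull(N) \subset \Acusp(N)$ be the sum of the isotypic components of the full representations, and $\mathcal{R}(N)$ its orthogonal complement in $L^2(N)$.
\end{definition}

The choice of $\sigma$ does not matter, by Lemma~\ref{testrep}, since $\pi$ determines $E \circ \sigma$.

Now let $\sigma$ be any parameter of level $N$, and fix $r$. An irreducible constituent of $r \circ \sigma$ is a constant twist of a lisse sheaf with determinant of finite order \cite[\S~1.3]{De}. So it is pure of some real weight $w$ \cite[Th\'eor\`eme~VII.6]{LaL}. Let $R$ be the largest value of $q^{w/2}$. The group $H^1_c$ of $r \circ \sigma$ has dimension $O(\deg N)$ by the Grothendieck-Ogg-Shafarevich formula. Its Frobenius eigenvalues have modulus at most $Rq^{1/2}$ \cite[Th\'eor\`eme~3.3.1]{De}. The Lefschetz formula therefore gives
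\begin{equation}\label{lefschetz}
   \sum_{y \in Y(\mathbb{F}_{q^d})} \tr r(\sigma({\rm Fr}_y)) = q^d \tr({\rm Fr}^d \mid r^{H_\sigma}) + O(R^d q^{d/2} \deg N).
\end{equation}
Only $O(q^{d/2})$ of the points $y$ are defined over a smaller field. So the same formula holds for $d \sum \tr r(\sigma({\rm Fr}_x))$, the sum being over the places $x \notin S$ of degree $d$.

\begin{proposition}\label{fullprop}
Let $\pi$ be full of level $N$, and let $r$ be a non-trivial irreducible representation of $\Gd$.
\begin{itemize}
   \item[(i)] Each $\pi_x$, $x \notin S$, is tempered.
   \item[(ii)] The classes $s_x(\pi)$, $\deg x = d$, become equidistributed for $\mu^{\rm ST}$ as $d \rightarrow \infty$.
   \item[(iii)] $L^S(s,\pi,r)$ is a polynomial in $q^{-s}$, and its zeros in $\Re(s) > 0$ have $\Re(s) = 1/2$.
\end{itemize}
\end{proposition}
\begin{proof}
The sheaf $r \circ \sigma$ is geometrically irreducible, non-constant, and has trivial determinant. So it is pure of weight zero, which gives (i). Then (ii) follows from \eqref{lefschetz} and Weyl's criterion. For (iii), only $H^1_c$ is non-zero. It is an extension of a space of weight one by a space of weights at most zero \cite[1.8.1 and 3.2.3]{De}.
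\end{proof}

\subsection{The rest of the spectrum}
The operators ${\rm R}(h)$ generate a commutative $C^*$-algebra on $\mathcal{R}(N)$. We describe its characters.

\begin{lemma}\label{spectrum}
Let $\Lambda$ be a character of this $C^*$-algebra. There is a parameter $\sigma$ of level $N$, not full, with $\Lambda(h_{r,x}) = \tr r(\sigma({\rm Fr}_x))$ for all $r$ and all $x \notin S$. The eigenvalues of $\sigma({\rm Fr}_x)$ on $V^\vee$ are the complex conjugates of those on $V$.
\end{lemma}
\begin{proof}
A dense subspace of $\mathcal{R}(N)$ is spanned by the cusp forms of non-full representations and by pseudo-Eisenstein series \cite[II.1--II.2]{MoWa}. The latter are attached to finitely many pairs $({\bf M},\tau)$. Here $\bf M$ is a proper standard Levi subgroup, and $\tau$ is a cuspidal representation of ${\bf M}(\A)$ with a non-zero vector fixed by $K(N) \cap {\bf M}(\A)$. After a twist, the central character of $\tau$ has finite order.

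Let $Z$ be the connected center of $\widehat{M}$, which parametrizes the unramified twists of $\tau$. On the Paley-Wiener sections that define the pseudo-Eisenstein series, $\mathcal{H}^S$ acts through the homomorphism
\[ \mathcal{H}^S \rightarrow \mathbb{C}[Z], \qquad h_{r,x} \mapsto \left( z \mapsto \tr r(s_x(\tau) z^{\deg x}) \right). \]
We include the non-full cuspidal representations by allowing ${\bf M} = {\bf G}$ and $Z = 1$.

The character $\Lambda$ vanishes on the intersection of the kernels of these finitely many homomorphisms, hence on one of the kernels. The ring $\mathbb{C}[Z]$ is integral over the image of $\mathcal{H}^S$, because $z \mapsto s_x(\tau)z^{\deg x}$ is a finite morphism to the variety of semisimple classes of $\Gd$. So $\Lambda$ is evaluation at a point $z \in Z$.

Let $\sigma_\tau$ be a parameter of $\tau$, and let $\sigma(w) = \sigma_\tau(w) z^{\deg w}$. It has level $N$ by Proposition~\ref{slopes}, applied to $\bf M$. It is not full, since either it takes values in $\widehat{M} \neq \Gd$ or $\tau$ was not full. The last assertion holds because $\Lambda$ respects adjoints.
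\end{proof}

Consider the self-adjoint Hecke functions
\[ T_d = \sum_{x \notin S,\ \deg x = d} h_{E,x}. \]
Put $B = 6^{\dim E}$. Given $n \geq 2$, let $d_0$ be the least integer with $q^{d_0} \geq n^3$.

\begin{lemma}\label{large}
Let $n$ be large and $\deg N \leq 3n$. For every $\Lambda$ as above, there is a $d \in \{ d_0, 2d_0, \ldots, Bd_0 \}$ with $|\Lambda(T_d)| \geq q^d/(4d)$.
\end{lemma}
\begin{proof}
Let $\sigma$ be given by Lemma~\ref{spectrum}, and let $R$ be as in \eqref{lefschetz} for $r = E$. We claim that $R \geq 1$, and that Frobenius has an eigenvalue of modulus $R$ on $E^{H_\sigma}$.

If $V \circ \sigma$ is pure of weight zero, this follows from Lemma~\ref{testrep}. Otherwise its largest weight $w$ is positive, as its determinant is trivial. By Lemma~\ref{spectrum}, $w$ is also the largest weight of $V^\vee \circ \sigma$. Let $V_1$ and $V_2$ be the parts of weight $w$ of $V \circ \sigma$ and $V^\vee \circ \sigma$. The eigenvalues of ${\rm Fr}_x$ on $V_2$ are the conjugates of those on $V_1$. They are therefore $q_x^w$ times those on $V_1^\vee$. By Chebotarev's theorem, $V_2$ is a constant twist of $V_1^\vee$. Thus $V_1 \otimes V_2$ contains a geometrically invariant vector. This subspace is the part of largest weight of ${\rm End}(V)$, and it lies in $E$ because the $\Gd$-invariants have weight zero. The claim follows.

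Let the $z_i$ be the Frobenius eigenvalues on $E^{H_\sigma}$. By the box principle, there is a $d = jd_0$, $1 \leq j \leq B$, with $|\arg z_i^d| \leq \pi/3$ for all $i$. Then $|\sum_i z_i^d| \geq R^d/2$, and \eqref{lefschetz} gives
\[ d \, |\Lambda(T_d)| \geq R^d \left( q^d/2 - O(nq^{d/2}) \right). \]
Since $q^{d/2} \geq n^{3/2}$, this is at least $q^d/4$ for large $n$.
\end{proof}

\subsection{Equidistributed vectors}
Let $\mu$ be one of the two product measures $\prod_{x \notin S} \mu^{\rm ST}$ and $\prod_{x \notin S} \mu_{k_x}^{\rm Pl}$. We say that $\phi \in L^2(N)$ is \emph{$\mu$-distributed up to height $y$} if
\[ \langle {\rm R}(h)\phi,\phi \rangle = \|\phi\|^2 \int \hat{h} \, d\mu \qquad \text{for all } h \in \mathcal{H}^S \text{ with } \hgt(h) \leq y. \]

\begin{proposition}\label{key}
Let $\epsilon > 0$ depend only on the root datum. Suppose that $\deg N \leq 3n$ and that $\phi \in L^2(N)$ is $\mu$-distributed up to height $\epsilon n$. Then the projection $\phi_{\mathcal{R}}$ of $\phi$ to $\mathcal{R}(N)$ satisfies
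\[ \|\phi_{\mathcal{R}}\|^2 \ll q^{-\delta n} \|\phi\|^2. \]
\end{proposition}
\begin{proof}
We may assume $n$ is large. Let $l = \lfloor \epsilon n/(2c_E B d_0) \rfloor$, and let $d$ run over $d_0, \ldots, Bd_0$. Then $T_d^{2l}$ has height at most $\epsilon n$.

With respect to $\mu$, the function $\widehat{T}_d$ is a sum of $O(q^d/d)$ independent real random variables, each bounded by $\dim E$. Since $E$ has no invariants, their means are zero in the Sato-Tate case and $O(q^{-d})$ in the Plancherel case, by \eqref{macdonald}. The usual moment bound for sums of bounded independent variables gives
\[ \langle {\rm R}(T_d)^{2l}\phi,\phi \rangle \leq (C l q^d/d)^l \, \|\phi\|^2, \]
with $C$ depending only on $k$ and $\bf G$.

The operator $\sum_d (4d/q^d)^{2l} {\rm R}(T_d)^{2l}$ is non-negative, and it preserves $\mathcal{R}(N)$ and $\Afull(N)$. By Lemma~\ref{large}, it is at least the identity on $\mathcal{R}(N)$. Hence
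\[ \|\phi_{\mathcal{R}}\|^2 \leq \sum_d (16 C l d/q^d)^l \, \|\phi\|^2 \leq B q^{-d_0 l/2} \|\phi\|^2, \]
because $16Cld = O(n)$ while $q^{d_0/2} \geq n^{3/2}$. Finally, $d_0 l \geq \epsilon n/(2c_E B) - d_0$ and $d_0 = O(\log n)$.
\end{proof}

\section{Poincar\'e series}\label{lg}

We now produce vectors to which Proposition~\ref{key} applies.

\subsection{Reduction theory}
Both lemmas of this subsection are quantitative forms of standard facts.

\begin{lemma}\label{product}
Let $g, z \in {\bf G}(\A)$ with $gzg^{-1} \in {\bf G}(k)$. Suppose that $z$ is congruent to $1$ modulo $N$ at the places of $S$, and that $2\hgt(g) + \hgt(z) < \deg N$. Then $z = 1$.
\end{lemma}
\begin{proof}
The matrix $g(z-1)g^{-1}$ has entries in $k$. The divisor of a non-zero entry would have degree at least $\deg N - 2\hgt(g) - \hgt(z) > 0$.
\end{proof}

For $g \in {\bf G}(\A)$, let $\Gamma_g$ be the finite group $K \cap g^{-1}{\bf G}(k)g$. The image of $gK$ in ${\bf G}(k) \backslash {\bf G}(\A)$ has volume $1/|\Gamma_g|$.

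\begin{lemma}\label{reduction}
There are a set $\mathcal{G}$ of representatives for ${\bf G}(k) \backslash {\bf G}(\A)/K$, a function $\nu : \mathcal{G} \rightarrow \mathbb{Z}_{\geq 0}$, and a constant $c_0$ depending only on the root datum, such that:
\begin{itemize}
   \item[(i)] $\hgt(g) \leq c_0\nu(g) + O(1)$, and the number of $g$ with $\nu(g) \leq y$ grows at most polynomially in $y$;
   \item[(ii)] for all $N$, the image of $\Gamma_g$ in $K/K(N)$ has order $\gg q^{\min(\nu(g),\deg N)}$;
   \item[(iii)] for all $N$, the functions in $\Acusp(N)$ vanish on $gK$ unless $\nu(g) \leq \deg N + O(1)$.
\end{itemize}
\end{lemma}
\begin{proof}
Fix a place $\infty$. For a dominant cocharacter $\lambda$ of $\bf T$, put $t_\lambda = \lambda(\varpi_\infty^{-1})$. The conjugates $t_\lambda^{-1} C t_\lambda$ of a compact set $C \subset {\bf T}(\A){\bf U}(\A)$ stay in a compact set. So the existence of Siegel sets \cite[I.2.1]{MoWa} lets us take representatives $g = t_\lambda \omega$, with $\omega$ in a finite set. Choose a simple root $\alpha$ with $\langle \alpha,\lambda \rangle$ maximal. Let $A$ be the divisor $\langle \alpha,\lambda \rangle \infty$, and let $\nu(g) = \deg A$. Then (i) is clear.

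Let $D$ be an effective divisor bounding the poles of the entries of all the $\omega^{\pm 1}$. Conjugation by $\omega^{\pm 1}$ takes $K(N'+2D)$ into $K(N')$, for every $N' \geq 0$. Write $u_\beta$ for the root homomorphisms and $\mathcal{L}(\cdot)$ for Riemann-Roch spaces. If $b \in \mathcal{L}(A-2D)$, then $g^{-1}u_\alpha(b)g \in \Gamma_g$. If this element lies in $K(N)$, then $b \in \mathcal{L}(A-N+2D)$. Comparing dimensions gives (ii).

Let ${\bf U}'$ be the unipotent radical of the maximal parabolic subgroup attached to $\alpha$. Its roots satisfy $\langle \beta,\lambda \rangle \geq \langle \alpha,\lambda \rangle$. So the group $C' = {\bf U}'(\A) \cap gK(N)g^{-1}$ contains $u_\beta(b)$ for every ad\`ele $b$ with divisor at least $N+2D-A$. If $\deg(A-N-2D)$ exceeds the degree of a canonical divisor, these ad\`eles and $k$ generate $\A$. Filtering ${\bf U}'$ by the heights of roots, we then get ${\bf U}'(\A) = {\bf U}'(k)C'$. A function of level $N$ thus agrees on $gK$ with its constant term along ${\bf U}'$, which proves (iii).
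\end{proof}

\subsection{Two families}\label{families}
Each family is described by an integer $n$, a level $N$, an open subgroup $K(N) \subset J \subset K$, and a function $f = f_S \otimes {\bf 1}_{K^S}$.

\emph{Family A.} The level $N$ is arbitrary, $n = \deg N$, $J = K(N)$ and $f = \vol(J)^{-1}{\bf 1}_J$.

\emph{Family B.} Here $\bf G$ is simple and adjoint. We fix:
\begin{itemize}
   \item a non-degenerate character $\psi$ of ${\bf U}(k) \backslash {\bf U}(\A)$, defined by a pinning and a character of $k \backslash \A$;
   \item a non-empty finite set of places $S_0$, outside of which $\psi$ is unramified;
   \item a $\psi_x$-generic supercuspidal representation $\pi_{0,x}$ of ${\bf G}(k_x)$, for each $x \in S_0$.
\end{itemize}
Haar measures are chosen so that ${\bf U}(k) \backslash {\bf U}(\A)$ and the ${\bf U}(\mathcal{O}_x)$, $x \notin S_0$, have volume one.

For $x \in S_0$, fix a unit vector $\xi_x$ on which the Whittaker functional does not vanish. Let
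\[ f_x(g) = d(\pi_{0,x}) \overline{\langle \pi_{0,x}(g)\xi_x,\xi_x \rangle}, \qquad I_x = \int_{{\bf U}(k_x)} \langle \pi_{0,x}(u)\xi_x,\xi_x \rangle \overline{\psi}_x(u) \, du, \]
where $d(\pi_{0,x})$ is the formal degree. The function $f_x$ projects $\pi_{0,x}$ onto $\mathbb{C}\xi_x$ and kills the other irreducible representations. We have $I_x > 0$. Indeed, for a large compact open subgroup $U_1$, it equals $\vol(U_1)$ times the squared norm of the $(U_1,\psi_x)$-component of $\xi_x$, and the Whittaker functional does not vanish on this component. Fix a divisor $N_0$ with support $S_0$ such that $K(N_0)$ fixes the $\xi_x$.

The variable in this family is a place $v \notin S_0$. Let $\mathcal{I} \subset {\bf G}(\mathcal{O}_v)$ be the inverse image of ${\bf U}(\mathbb{F}_{q_v})$. Let $t \in {\bf T}(k_v)$ satisfy $\alpha(t) = \varpi_v^{-1}$ for all simple roots $\alpha$. Choose an affine generic character $\chi$ of $\mathcal{I}$, in the sense of \cite[\S~9]{GrRe}, such that
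\[ \chi(u) = \psi_v(tut^{-1}), \qquad u \in {\bf U}(\mathcal{O}_v). \]
Thus $\chi$ is non-trivial on the root group of each simple affine root, and trivial on those of the other positive affine roots and on $\mathcal{I} \cap {\bf T}(k_v)$. Put $f_v = \vol(\mathcal{I})^{-1}\overline{\chi}\,{\bf 1}_{\mathcal{I}}$, and
\[ n = \deg v, \qquad N = N_0 + 2v, \qquad J = \{ \kappa \in K(N_0) \mid \kappa_v \in \mathcal{I} \}. \]
The operator ${\rm R}(f)$ has cuspidal image, because the $f_x$, $x \in S_0$, are supercuspidal coefficients.

The following lemma is due to Gross and Reeder. We recall the argument.

\begin{lemma}\label{simple}
Let $\xi$ be a $\chi$-eigenvector of $\mathcal{I}$ in a unitary representation of ${\bf G}(k_v)$. The coefficient $c(g) = \langle g\xi,\xi \rangle$ has compact support, and this support meets ${\bf U}(k_v)$ inside ${\bf U}(\mathcal{O}_v)$.
\end{lemma}
\begin{proof}
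Let $b$ be the point of the fundamental alcove where the simple affine roots take a common value. By the Bruhat decomposition, each double coset of $\mathcal{I}$ contains a $g$ normalizing $\bf T$. Suppose $gb \neq b$. A positive combination of the simple affine roots is constant, so one of them, $a$, has $a(g^{-1}b) > a(b)$. Then $ga$ is positive and not simple. For $j$ in the root group of $a$ we get $\chi(j)c(g) = c(gj) = c(gjg^{-1} \cdot g) = c(g)$, whence $c(g) = 0$.

So $c$ is supported on the stabilizer of $b$, which is compact. An element of ${\bf U}(k_v)$ preserves the types of vertices. If it fixes $b$, it fixes the alcove pointwise, and so it lies in ${\bf G}(\mathcal{O}_v)$.
\end{proof}

In both families $f$ is a self-adjoint idempotent that transforms by a character of $J$ on either side. We have $f(1) \asymp [K:J]$, the height of $f$ is bounded, and $\deg N \leq 3n$ for large $n$.

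\subsection{Counting cusp forms}

\begin{proposition}\label{count}
Fix a spherical Hecke function $h$, and let $N$ vary in Family A or B with $h \in \mathcal{H}^S$. Let $\mathcal{B}$ be either $\Acusp(N)$ or $\Afull(N)$. Then
\[ \tr({\rm R}(f_S \otimes h) \mid \mathcal{B}) = \mathsf{v} f(1) \left( h(1) + O(q^{-\delta n}) \right). \]
\end{proposition}
\begin{proof}
We may assume $n$ is large. Define $\eta$ by $(m^2+1)(2c_0+1)\eta = 1/2$. Let $S_1 = S$ in Family A, and $S_1 = \{v\}$ in Family B. Call $y = g\kappa$, with $g \in \mathcal{G}$ and $\kappa \in K$, \emph{free} if $\nu(g) \leq \eta n$ and there is no $z \neq 1$ in $y^{-1}{\bf G}(k)y$ with
\[ \hgt(z) \leq \eta n \qquad \text{and} \qquad z_x \in J_x \text{ for all } x \in S_1. \]
This condition depends only on the double coset ${\bf G}(k)yJ$.

\emph{Most points are free.} We claim that the non-free points have volume $O(q^{-\delta n})$, and that only $O([K:J]q^{-\delta n})$ non-free double cosets meet the support of $\Acusp(N)$.

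By Lemma~\ref{reduction}(ii) we have $|\Gamma_g| \gg q^{\nu(g)}$. So the region $\nu(g) > \eta n$ has volume $O(q^{-\eta n/2})$. By parts (i) and (iii), only polynomially many $g$ remain to be considered, and it suffices to show that each $gK$ meets $O([K:J]q^{-\delta n})$ non-free double cosets.

In Family A, if $\nu(g) \leq \eta n$, all points of $gK$ are free by Lemma~\ref{product}. If $\nu(g) > \eta n$, then $\Gamma_g$ has $O([K:J]q^{-\eta n})$ orbits on $K/J$, by Lemma~\ref{reduction}(ii).

For Family B, note that an element $\bar{z} \neq 1$ of ${\bf G}(\mathbb{F}_{q_v})$ fixes a proportion $O(q^{-n})$ of the cosets of ${\bf U}(\mathbb{F}_{q_v})$. This is because the condition $\kappa^{-1}\bar{z}\kappa \in {\bf U}$ defines a proper closed subset of $\bf G$, by equations of bounded degree. If $\nu(g) > \eta n$, we apply Lemma~\ref{reduction}(ii) to the divisor $v$. Burnside's lemma then shows that $\Gamma_g$ has $O([K:J]q^{-\eta n})$ orbits on $K/J$.

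Suppose now that $\nu(g) \leq \eta n$. Consider the $\gamma \in {\bf G}(k)$, $\gamma \neq 1$, for which $g^{-1}\gamma g$ is integral at $v$ and has height at most $\eta n$. By Lemma~\ref{product}, each $g^{-1}\gamma g$ is non-trivial modulo $v$. The heights of these $\gamma$ are at most $y_0 = (2c_0+1)\eta n + O(1)$. Choosing first a polar divisor and then the matrix entries, we see that there are $O(q^{(m^2+1)y_0}) = O(q^{n/2})$ of them. So $g\kappa$ is non-free for a proportion $O(q^{-n/2})$ of the cosets $\kappa J$. This proves the claim.

\emph{The trace.} Let $\phi_y \in L^2(N)$ be the Poincar\'e series
\[ \phi_y(g) = \sum_{\gamma \in {\bf G}(k)} f(g^{-1}\gamma y). \]
It satisfies $\langle \phi,\phi_y \rangle = ({\rm R}(f)\phi)(y)$. If $y$ is free and $h' \in \mathcal{H}^S$ has height at most $\eta n/2$, then
\[ \langle {\rm R}(h')\phi_y,\phi_y \rangle = \sum_{\gamma \in {\bf G}(k)} (f_S \otimes h')(y^{-1}\gamma y) = f(1)h'(1). \]
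So $\|\phi_y\|^2 = f(1)$, and $\phi_y$ is distributed according to the Plancherel measure up to height $\eta n/2$.

Let $\{\phi_i\}$ be an orthonormal basis of ${\rm R}(f)\mathcal{B}$. The projection of $\phi_y$ to $\mathcal{B}$ is $\phi_{y,\mathcal{B}} = \sum_i \overline{\phi_i(y)}\phi_i$, and
\[ \tr({\rm R}(f_S \otimes h) \mid \mathcal{B}) = \int_{{\bf G}(k) \backslash {\bf G}(\A)} \langle {\rm R}(h)\phi_{y,\mathcal{B}},\phi_{y,\mathcal{B}} \rangle \, dy. \]
The orthogonal complement of $\mathcal{B}$ lies in $\mathcal{R}(N)$. So at a free point the integrand is $f(1)(h(1) + O(q^{-\delta n}))$, by Proposition~\ref{key}.

At any point the integrand is $O(\sum_i |\phi_i(y)|^2)$. The restrictions of the $\phi_i$ to a given double coset are all proportional. By Bessel's inequality, the integral of $\sum_i |\phi_i|^2$ over that double coset is at most one. The claim now gives the proposition.
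\end{proof}

\subsection{A Whittaker-Poincar\'e series}
We turn to Family B. The Whittaker coefficient of an automorphic form is
\[ {\rm Wh}(\phi) = \int_{{\bf U}(k) \backslash {\bf U}(\A)} \phi(u)\overline{\psi}(u) \, du. \]
Let $P$ be the vector in ${\rm R}(f)\Acusp(N)$ such that $\langle \phi,P \rangle = {\rm Wh}({\rm R}(t)\phi)$ for all $\phi$ in this space. Put
\[ I = \vol(t\,{\bf U}(\mathcal{O}_v)\,t^{-1}) \prod_{x \in S_0} I_x > 0. \]

\begin{proposition}\label{poincare}
There is an $\epsilon > 0$, depending only on the root datum, such that the following holds for large $n$. We have $\|P\|^2 = f(1)I$, and $P$ is distributed according to the Sato-Tate measure up to height $\epsilon n$.
\end{proposition}
\begin{proof}
Let $h \in \mathcal{H}^S$ and $\Phi = f_S \otimes h$. The kernel of ${\rm R}(\Phi)$ gives
\[ \langle {\rm R}(h)P,P \rangle = \iint \sum_{\gamma \in {\bf G}(k)} \Phi(t^{-1}u_1^{-1}\gamma u_2 t) \, \overline{\psi}(u_1)\psi(u_2) \, du_1 du_2, \]
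with $u_1, u_2 \in {\bf U}(k) \backslash {\bf U}(\A)$. By strong approximation, we may take $u_1$ and $u_2$ in a fixed compact set that is integral outside $S_0$. We show that only $\gamma \in {\bf U}(k)$ contribute.

Fix finitely many dominant weights $\lambda$ that generate $X^*({\bf T})$, one of them regular. Let $e_\lambda$ be a highest weight vector in the corresponding Weyl module over $\mathbb{F}_p$. By the Bruhat decomposition, an element of ${\bf G}(k)$ fixing all the $e_\lambda$ lies in ${\bf U}(k)$.

Suppose $\gamma = u_1 t z t^{-1} u_2^{-1}$ with $z$ in the support of $\Phi$. At $v$ we have $z_v e_\lambda \equiv e_\lambda \bmod \mathfrak{p}_v$. The operators $\lambda(t)^{-1}t$ and $u_{1,v}$ are integral and fix $e_\lambda$. Hence the coordinates of $\gamma e_\lambda - e_\lambda$ vanish at $v$. Their poles have degree at most $c \hgt(h) + O(1)$, where $c$ depends only on the root datum. If $\hgt(h) \leq n/(2c)$ and $n$ is large, they are zero, and so $\gamma \in {\bf U}(k)$.

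Unfolding, and using \eqref{CS}, we obtain
\[ \langle {\rm R}(h)P,P \rangle = \int_{{\bf U}(\A)} \Phi(t^{-1}ut)\psi(u) \, du = f(1) \, I \int \hat{h} \, d\mu^{\rm ST}, \]
where $\mu^{\rm ST}$ now stands for the product over $x \notin S$.
\end{proof}

\section{The Sato-Tate law and Whittaker coefficients}\label{main}

\subsection{Main theorem}

\begin{theorem}\label{mainthm}
Let $\bf G$ be a split semisimple group over a global function field $k$. There is a $\delta > 0$, depending only on the root datum of $\bf G$, such that for all effective divisors $N \neq 0$, both $\dim \Acusp(N)$ and $\dim \Afull(N)$ are equal to
\[ \mathsf{v} \, [K:K(N)] \left( 1 + O(q^{-\delta \deg N}) \right). \]
In particular, outside a subspace of relative dimension $O(q^{-\delta \deg N})$, the cusp forms of level $N$ have Zariski dense parameter and satisfy \emph{(i)--(iii)} of Proposition~\ref{fullprop}.
\end{theorem}
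\begin{proof}
Apply Proposition~\ref{count} to Family A, with $h$ the unit of $\mathcal{H}^S$.
\end{proof}

\begin{corollary}
Let $\bf M$ be a maximal Levi subgroup of a split reductive group, and suppose it is not a torus. Consider the cusp forms of level $N$ on ${\bf M}(\A)$ that are invariant under the maximal central torus. Outside a subspace of relative dimension $O(q^{-\delta \deg N})$, they belong to representations $\pi$ with the following property. For each Langlands-Shahidi representation $r_i$ of dimension greater than one, $L^S(s,\pi,r_i)$ is entire, and its zeros in $\Re(s) > 0$ lie on $\Re(s) = 1/2$.
\end{corollary}
\begin{proof}
Let $\bf G$ be the quotient of $\bf M$ by its maximal central torus. This torus is split, so the forms in question are the cusp forms of level $N$ on $\bf G$. The group $\Gd$ is the derived group of $\widehat{M}$, and $r_i$ remains irreducible on it.
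\end{proof}

No genericity is assumed in the corollary.

\subsection{The Lapid-Mao conjecture on average}
Let $\bf G$ be simple and adjoint, with the data of Family B. Let $\mathcal{F}_v$ be the set of isomorphism classes of full cuspidal representations $\pi$ such that:
\begin{itemize}
   \item $\pi_x \cong \pi_{0,x}$ for $x \in S_0$;
   \item the $\chi$-eigenspace of $\mathcal{I}$ in $\pi_v$ has dimension $a(\pi) > 0$;
   \item $\pi_x$ is unramified for $x \notin S = S_0 \cup \{v\}$.
\end{itemize}
Let $m(\pi)$ be the cuspidal multiplicity of $\pi$. By Lemma~\ref{simple}, $\pi_v$ is supercuspidal. By Proposition~\ref{fullprop}, $L^S(1,\pi,{\rm Ad})$ is finite and non-zero. Put $\Delta^S = \prod_i \zeta_k^S(d_i)$.

Suppose ${\rm Wh}$ is non-zero on the $\pi$-isotypic cusp forms. By uniqueness of Whittaker functionals \cite{Sha}, there is exactly one irreducible subspace $\pi^{\rm gen}$ of the isotypic space such that ${\rm Wh}$ vanishes on its orthogonal complement. For the same reason, there is a number $\rho(\pi)$ such that
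\begin{equation}\label{defrho}
   |{\rm Wh}(\varphi)|^2 = \frac{\rho(\pi)}{\mathsf{v}} \, \frac{\Delta^S}{L^S(1,\pi,{\rm Ad})} \int_{{\bf U}(k_S)} \langle {\rm R}(u)\varphi,\varphi \rangle \overline{\psi}(u) \, du
\end{equation}
for all $K^S$-fixed $\varphi \in \pi^{\rm gen}$. It is the inverse of the constant $c_\pi^{\psi}$ of \cite{LaMa}. If ${\rm Wh}$ vanishes on the isotypic space, we put $\rho(\pi) = 0$.

The centralizer of a full parameter is the center of $\Gd$. So the function field form of \cite[Conjecture~1.1]{LaMa} reads as follows for our family.

\begin{conjecture*}[Lapid-Mao]
If $\pi \in \mathcal{F}_v$ is globally $\psi$-generic, then $\rho(\pi) = 1$.
\end{conjecture*}

\begin{theorem}\label{LMthm}
Let $\bf G$ be split, simple and adjoint over a global function field $k$. Fix $\psi$, $S_0$, the generic supercuspidal representations $\pi_{0,x}$, and a function $h \in \mathcal{H}^{S_0}$. As $\deg v \rightarrow \infty$, the two sums
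\[ \sum_{\pi \in \mathcal{F}_v} a(\pi) \rho(\pi) \hat{h}(\pi) \qquad \text{and} \qquad \sum_{\pi \in \mathcal{F}_v} a(\pi) m(\pi) \hat{h}(\pi) \]
are both equal to $\mathsf{v} f(1) ( h(1) + O(q_v^{-\delta}) )$, where $\delta > 0$ depends only on the root datum. In particular,
\[ \sum_{\pi \in \mathcal{F}_v} a(\pi)\rho(\pi) = \left( 1 + O(q_v^{-\delta}) \right) \dim {\rm R}(f)\Acusp(N). \]
\end{theorem}

Here $h$ is the unit at all but finitely many places, so we regard it as an element of $\mathcal{H}^S$ once $\deg v$ is large. The last sum is then non-zero, and we obtain a complement to the globalization results of \cite[Lemma~3.1]{Lo} and \cite{GaLo,GHS}.

\begin{corollary}
For every place $v$ of large enough degree, the $\pi_{0,x}$, $x \in S_0$, are the local components of a globally $\psi$-generic cuspidal representation that is unramified outside $S_0 \cup \{v\}$ and has Zariski dense parameter.
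\end{corollary}

\subsection{Proof of Theorem~\ref{LMthm}}
The second sum is the trace of ${\rm R}(f_S \otimes h)$ on $\Afull(N)$. Proposition~\ref{count} evaluates it, as well as $\dim {\rm R}(f)\Acusp(N)$. It remains to treat the first sum.

Let $P_\pi$ be the $\pi$-isotypic component of $P$. Then $\|P_\pi\|^2$ is the sum of $|{\rm Wh}({\rm R}(t)\varphi)|^2$ over an orthonormal basis of ${\rm R}(f)\pi^{\rm gen}$, a space of dimension $a(\pi)$. For each basis vector $\varphi$, Lemma~\ref{simple} shows that the integral in \eqref{defrho}, evaluated on ${\rm R}(t)\varphi$, equals $I$. Since $\|P\|^2 = f(1)I$, we obtain
\begin{equation}\label{weights}
   a(\pi)\rho(\pi) = \mathsf{v} f(1) \, \frac{\|P_\pi\|^2}{\|P\|^2} \, \frac{L^S(1,\pi,{\rm Ad})}{\Delta^S}.
\end{equation}
This also holds when ${\rm Wh}$ vanishes on the isotypic space, both sides being zero. Note that $\Delta^S \asymp 1$.

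\emph{Truncating the $L$-value.} Define $b_j \in \mathcal{H}^S$ by
\[ \sum_{j \geq 0} \hat{b}_j u^j = \prod_{x \notin S} \det(1 - u^{\deg x}{\rm Ad}(s_x))^{-1}. \]
By \eqref{heckeheight}, $\hgt(b_j) \leq c_{\rm Ad}\,j$. With $\epsilon$ as in Proposition~\ref{poincare}, let
\[ y = \lfloor \epsilon n/(4c_{\rm Ad}) \rfloor, \qquad b = \sum_{j \leq y} q^{-j}b_j. \]

Let $\pi \in \mathcal{F}_v$, and write $L_\pi(u) = \sum_j \hat{b}_j(\pi)u^j$. The coefficient of $u^d/d$ in $\log L_\pi(u)$ is the left side of \eqref{lefschetz} for $r = {\rm Ad}$. It is $O(q^d)$ by temperedness, and $O(nq^{d/2})$ because $\pi$ is full. On the circle $|u| = q^{-3/4}$ we thus have
\[ |\log L_\pi(u)| \ll \sum_{d \geq 1} \min(q^{d/4},nq^{-d/4}) \ll \sqrt{n}. \]
Cauchy's inequality gives $|\hat{b}_j(\pi)| \leq e^{O(\sqrt{n})}q^{3j/4}$. Hence, uniformly in $\pi \in \mathcal{F}_v$,
\begin{equation}\label{truncate}
   L^S(1,\pi,{\rm Ad}) = \hat{b}(\pi) + O(q^{-\delta n}).
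\end{equation}

\emph{Restoring the other forms.} We have
\[ \sum_{\pi \in \mathcal{F}_v} \|P_\pi\|^2 \hat{h}(\pi)\hat{b}(\pi) = \langle {\rm R}(hb)P,P \rangle - \langle {\rm R}(hb)P,P_{\mathcal{R}} \rangle. \]
For large $n$, the product of $hb$ with its adjoint has height at most $\epsilon n$. On the support of $\mu^{\rm ST}$, comparison with the zeta function of $X$ raised to the power $\dim {\bf G}$ shows that $|\hat{b}| \ll n^{\dim {\bf G}}$. So Proposition~\ref{poincare} gives $\|{\rm R}(hb)P\| \ll n^{\dim {\bf G}}\|P\|$. By Proposition~\ref{key} and the Cauchy-Schwarz inequality,
\begin{equation}\label{restore}
   \sum_{\pi \in \mathcal{F}_v} \frac{\|P_\pi\|^2}{\|P\|^2} \hat{h}(\pi)\hat{b}(\pi) = \int \hat{h}\hat{b} \, d\mu^{\rm ST} + O(q^{-\delta n}).
\end{equation}

\emph{The main term.} We may assume that $h$ is a pure tensor. The power series
\[ \Psi(u) = \sum_{j \geq 0} u^j \int \hat{h}\hat{b}_j \, d\mu^{\rm ST} \]
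is then an Euler product. At the finitely many places where $h$ is not the unit, its factors are holomorphic for $|u| < 1$. At the other places they are given by \eqref{molien}, with $u^{\deg x}$ in place of $u$. Since all $d_i \geq 2$, the function $\Psi$ is holomorphic and bounded on $|u| \leq q^{-3/4}$, uniformly in $v$. By Cauchy's inequality and \eqref{macdonald},
\begin{equation}\label{mainterm}
   \int \hat{h}\hat{b} \, d\mu^{\rm ST} = \Psi(q^{-1}) + O(q^{-y/4}) = h(1)\Delta^S + O(q^{-\delta n}).
\end{equation}

The numbers $\hat{h}(\pi)$ are bounded, and $\sum_\pi \|P_\pi\|^2 \leq \|P\|^2$. So \eqref{weights}--\eqref{mainterm} combine to give
\[ \sum_{\pi \in \mathcal{F}_v} a(\pi)\rho(\pi)\hat{h}(\pi) = \mathsf{v} f(1) \left( h(1) + O(q^{-\delta n}) \right). \]
Since $q^n = q_v$, the theorem is proved. \qed

\begin{remark}\label{finalremark}
Theorem~\ref{LMthm} gives no information on the variance of $\rho(\pi)$. It does show that one inequality would suffice for almost all forms. Suppose $\rho(\pi) \leq 1$ on $\mathcal{F}_v$. Then the terms of $\sum_\pi a(\pi)(m(\pi) - \rho(\pi))$ are non-negative, and their sum is $O(f(1)q_v^{-\delta})$. Hence all but a proportion $O(q_v^{-\delta/2})$ of the family would be globally generic, have multiplicity one, and satisfy $\rho(\pi) \geq 1 - q_v^{-\delta/2}$. We have not proved the inequality $\rho(\pi) \leq 1$.
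\end{remark}

\end{document}
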